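\documentclass[10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\usepackage[ruled]{algorithm2e}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\ii}{\mathrm{i}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\arabic{section}.\arabic{equation}}

\title{Oblique Pursuits for Compressed Sensing\\ Off the Grid, Without Separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Fourier imaging, radar, and spectroscopy, the data are modeled as a sum of $s$ exponentials whose frequencies lie on no grid and may be arbitrarily close. The associated dictionary is completely coherent. Guarantees for recovery from nearly $s$ samples have assumed separated frequencies or an incoherent Hankel matrix, while guarantees without such assumptions have required a higher power of $s$.

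We show that these assumptions are unnecessary. On a $d$-dimensional array of side $O(n)$, one set of $O(s\ln^2(2s)\ln^{d+1}n)$ samples, drawn with a fixed variable density, is a restricted isometry on all sums of $s$ damped or undamped exponentials. More generally, it is a restricted isometry on all arrays of Hankel rank at most $s$. An oblique pursuit recovers every such array stably and at a linear rate, and nuclear norm minimization succeeds with no incoherence condition. For the restricted isometry, the number of samples is optimal up to the factor $\ln^2(2s)$ when $2^{d+1}\le s\le\sqrt n$. In continuous time, we interpolate a noisy $s$-Fourier-sparse signal with no frequency gap, using a number of samples and a running time that are both nearly linear in $s$.
\end{abstract}

\section{Introduction}

\subsection{Compressed Sensing Off the Grid}

Fix a dimension $d$. Let $n\ge4$ be a power of two and let $\Gamma=\{1,\ldots,2n-1\}^d$.\footnote{A cube of any other side length at least 7 is a union of $2^d$ cubes of this form, which can be treated separately.} The signals of interest are
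\begin{equation}
x(t)=\sum_{j=1}^s c_j\,\lambda_{j,1}^{t_1}\cdots\lambda_{j,d}^{t_d},\qquad t\in\Gamma,
\label{eq:model}
\end{equation}
with unknown complex $c_j$ and $\lambda_{j,i}$. When $|\lambda_{j,i}|=1$, the array $x$ is the Fourier data of $s$ point sources at arbitrary positions. Other moduli model damping. The task is to recover $x$ from a few of its entries.

The \textit{Hankel matrix} of $x$ is
\[
H(x)_{a,a'}=x(a+a'+\mathbf 1),\qquad a,a'\in\{0,\ldots,n-1\}^d,
\]
where $\mathbf 1=(1,\ldots,1)$. Each term of (\ref{eq:model}) contributes a matrix of rank at most one. We therefore work with the larger class
\[
\Sigma_s=\{x\in\C^\Gamma:\ \mathrm{rank}\,H(x)\le s\}.
\]
This class is closed, so it also contains the signals that arise when frequencies collide.

\subsection{Motivation: Guarantees That Depend on Separation}

Lee, Bresler, and Junge \cite{LBJ} sought guarantees for compressed sensing that survive in practical acquisition systems. Their restricted biorthogonality property (RBOP) and oblique pursuits accommodate nonuniform sampling and non-tight frames. Their dictionary, however, must be a well-conditioned basis or have a small restricted isometry constant. The dictionary of all exponentials is at the opposite extreme. Two atoms can be nearly parallel, and the coefficients $c_j$ can be arbitrarily large compared with $\norm{x}_2$.

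Later work on (\ref{eq:model}) has followed two directions. The first obtains a nearly linear number of samples by restricting the signal. Tang \textit{et al.} \cite{TBSR} assume separated frequencies and random signs. Chen and Chi \cite{CC} minimize the nuclear norm of $H(x)$, with a number of samples proportional to an incoherence parameter of this matrix; see also \cite{YKJL}. The analysis of Hankel iterative hard thresholding in \cite{CWW} depends on both incoherence and conditioning. It is known that nuclear norm minimization can succeed for close frequencies \cite{Yi}, and that no separation is needed when samples are replaced by dense Gaussian measurements \cite{CQXY}.

The second direction allows arbitrary real frequencies in one dimension and pays in samples. Chen, Kane, Price, and Song \cite{CKPS} gave an algorithm that is polynomial in $s$. Up to logarithms, $s^4$ samples suffice with exhaustive search \cite{CP}, and also in polynomial time \cite{SSWZ}. A union bound over the frequencies cannot reach the linear rate: there are at least exponentially many candidates in $s$, and the failure probability for one candidate is of order $e^{-m/s}$ with $m$ samples.

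To our knowledge, it was open whether a nearly linear number of samples suffices for stable recovery without separation, even with unlimited computation.

\subsection{Contributions}

Define a probability distribution $\nu$ on $\Gamma$ by
\begin{equation}
b(t)=\prod_{i=1}^d\min(t_i,2n-t_i),\qquad W=\sum_{t\in\Gamma}\frac1{b(t)},\qquad \nu(t)=\frac{1}{W\,b(t)}.
\label{eq:nu}
\end{equation}
Here $b(t)$ is the number of times $x(t)$ appears in $H(x)$, and $W\le(2+2\ln n)^d$. Draw $\omega_1,\ldots,\omega_m$ independently from $\nu$. Following \cite{LBJ}, pair the sensing matrix $A$ with a dual matrix $\tA$:
\[
(Ax)_k=x(\omega_k),\qquad(\tA x)_k=\frac{x(\omega_k)}{m\,\nu(\omega_k)}.
\]
Then $\E\tA^*A=I$. For $z\in\C^m$ let $\norm{z}_\nu^2=\frac1m\sum_k|z_k|^2/\nu(\omega_k)$, so that $\E\norm{Ax}_\nu^2=\norm{x}_2^2$.

\begin{theorem}
\label{thm:main}
Let $\eta\in(0,1)$ and
\[
m\ge C\,s\,(\ln n)^d\left[\ln^2(2s)\ln n+\ln(1/\eta)\right].
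\]
With probability at least $1-\eta$, the following hold simultaneously for all $x\in\Sigma_s$.
\begin{enumerate}
\item $\frac34\norm{x}_2^2\le\norm{Ax}_\nu^2\le\frac54\norm{x}_2^2$.
\item For every $z\in\C^m$, Algorithm~\ref{alg} with the multiscale lifting, applied to $y=Ax+z$, satisfies
\[
\norm{x_j-x}_2\le2^{-j}\norm{x}_2+5\norm{z}_\nu,\qquad j\ge0.
\]
\item $x$ is the unique minimizer of $\norm{H(x')}_*$ subject to $Ax'=Ax$.
\end{enumerate}
\end{theorem}

No assumption is made on the frequencies, damping, signs, or dynamic range. Theorem~\ref{thm:lower} shows that any weighted set of samples satisfying the first conclusion has at least $c\,s\ln^{d+1}n$ points, for $2^{d+1}\le s\le\sqrt n$. The density must be nonuniform, since the indicator of a corner of $\Gamma$ belongs to $\Sigma_1$.

The second main result concerns the continuous-time model of \cite{CKPS,CP,SSWZ}. It reduces the exponent of $s$ to one, for both samples and time.

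\begin{theorem}
\label{thm:fast}
Let $f(t)=\sum_{j=1}^sc_je^{2\pi\ii\xi_jt}$ with arbitrary $\xi_j\in[-F,F]$. Let $g\in L_2[0,1]$ be fixed and let $\epsilon\in(0,\frac12)$. There is a randomized algorithm that, given $s,F,\epsilon$, uses
\[
s\cdot\ln^{O(1)}\big(s(F+2)/\epsilon\big)
\]
evaluations of $y=f+g$ in $[0,1]$ and arithmetic operations, and returns a piecewise trigonometric polynomial $\widehat f$ such that, with probability at least $0.9$,
\[
\norm{\widehat f-f}_{L_2[0,1]}\le C\big(\norm{g}_{L_2[0,1]}+\epsilon\norm{f}_{L_2[0,1]}\big).
\]
\end{theorem}

The proof of Theorem~\ref{thm:main} never refers to the frequencies. The discrete Fourier coefficients of the antidiagonal sums of a matrix form the diagonal of a unitarily equivalent matrix. If the matrix has low rank, these coefficients are therefore compressible in the usual, on-grid sense. We localize this fact to dyadic boxes and obtain an RBOP on \emph{all} low-rank matrices, Hankel or not. A truncated singular value decomposition can then replace the projection onto $\Sigma_s$, for which no efficient algorithm is known.

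Several ingredients come from earlier work. Densities that grow like the reciprocal of the distance to the boundary appear in \cite{CP,AKM}. Liu \cite{Liu} showed that measurement matrices of small operator norm give restricted isometries on low-rank matrices, and Theorem~\ref{thm:rbop} is a result of that type. Our only substantial probabilistic input is the on-grid estimate of \cite{BDJR}, which builds on \cite{HR}. Algorithm~\ref{alg} combines oblique hard thresholding \cite{LBJ} with Cadzow's denoising step \cite{Cad}; with a single Hankel matrix it is a reweighted form of the iteration in \cite{CWW}. Recovery is deduced from the RBOP by standard arguments \cite{JMD,RFP}. Theorem~\ref{thm:fast} uses reproducing filters of shift-invariant spaces. These filters, their autoconvolutions, and a dyadic treatment of the boundary were developed for denoising fully observed signals in \cite{HJNO,Ost}.

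\subsection{Organization of the Paper}

Section~\ref{sec:alg} gives the algorithms and their guarantees under the RBOP. Section~\ref{sec:rbop} establishes the RBOP, deduces Theorem~\ref{thm:main}, and states the lower bound. Section~\ref{sec:fast} treats sublinear time, and Section~\ref{sec:conc} concludes. Proofs are in the Appendix.

\subsection{Notation}

The symbols $C,c$ denote positive constants that depend only on $d$ and may change between occurrences. Inner products are conjugate linear in the first argument. The Frobenius and nuclear norms are $\norm{\cdot}_F$ and $\norm{\cdot}_*$, and $\sigma_i$ is the $i$th largest singular value. For a tuple $Z=(Z_B)$ of matrices, $\norm{Z}_F^2=\sum_B\norm{Z_B}_F^2$. The \textit{block rank} of $Z$ is $\max_B\mathrm{rank}\,Z_B$.

\section{Oblique Pursuit Algorithms}
\label{sec:alg}

\subsection{Hankel Liftings}

In one dimension, a \textit{block} is an interval $o+\{1,\ldots,2p-1\}$, where $p\in\{1,2,4,\ldots,n\}$ and $o\in\{0,2n-2p\}$. Thus each block is anchored at the left or the right end, and the single block with $p=n$ is anchored at both. In $d$ dimensions, a block $B$ is a product of such intervals. Its Hankel matrix is
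\[
H_B(x)_{a,a'}=x(o+a+a'+\mathbf 1),\qquad a,a'\in\textstyle\prod_i\{0,\ldots,p_i-1\}.
\]
This is a submatrix of $H(x)$. Given coefficients $\gamma_B=\prod_i\gamma(p_i)$, define the \textit{lifting}
\[
\cH x=\big(\sqrt{\gamma_B}\,H_B(x)\big)_B.
\]
If $x\in\Sigma_s$, then $\cH x$ has block rank at most $s$. The operator $\cH^*\cH$ is multiplication by a weight $w$ on $\Gamma$. We use two liftings.
\begin{itemize}
\item \textit{Plain lifting:} $\gamma(n)=1$ and $\gamma(p)=0$ for $p<n$. Then $\cH=H$ and $w=b$.
\item \textit{Multiscale lifting:} $\gamma(n)=1/n$ and $\gamma(p)=1/(2p)$ for $p<n$. Then $w\equiv1$.
\end{itemize}
By the product structure and symmetry, it suffices to check the last claim for $d=1$ and $q\le t\le2q\le n$, where $q$ is a power of two. The left block with parameter $p$ contains $x(t)$ exactly $\max\{0,\min(t,2p-t)\}$ times. Also,
\begin{equation}
\sum_{p\ge p_0}\gamma(p)=\frac1{p_0}\qquad\text{for }p_0\in\{1,2,4,\ldots,n\}.
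\label{eq:gamma}
\end{equation}
Hence $w(t)=(2q-t)/(2q)+t/(2q)=1$.

For either lifting, put
\[
\cH^\dagger=w^{-1}\cH^*,\qquad\norm{x}_w=\norm{\cH x}_F,\qquad\norm{z}_{\nu,w}^2=\frac1m\sum_k\frac{w(\omega_k)|z_k|^2}{\nu(\omega_k)}.
\]
Then $\cH^\dagger\cH=I$ and $\cH\cH^\dagger$ is an orthogonal projector. In particular, $\norm{\cH^\dagger Z}_w\le\norm{Z}_F$.

\begin{definition}
The \textit{restricted biorthogonality constant} $\theta_r$ of $(A,\tA)$ for the lifting $\cH$ is the least $\delta$ such that
\[
\big|\langle Z',\cH(\tA^*A-I)\cH^\dagger Z\rangle\big|\le\delta\norm{Z}_F\norm{Z'}_F
\]
for all tuples $Z,Z'$ of block rank at most $r$.
\end{definition}

The matrices in this definition need not be Hankel. The matrix $\tA^*A$ is diagonal, with entries $\rho(t)=|\{k:\omega_k=t\}|/(m\nu(t))$. Writing $u=\cH^*Z$ and $u'=\cH^*Z'$, we have
\begin{equation}
\langle Z',\cH(\tA^*A-I)\cH^\dagger Z\rangle=\sum_{t\in\Gamma}(\rho(t)-1)\frac{\overline{u'(t)}\,u(t)}{w(t)}.
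\label{eq:form}
\end{equation}

\subsection{Oblique Hankel Thresholding}

Let $T_s$ replace each matrix of a tuple by a best approximation of rank at most $s$ in the Frobenius norm.

\begin{algorithm}
\caption{Oblique Hankel Thresholding}
\label{alg}
$x_0\leftarrow0$\;
\For{$j=0,1,2,\ldots$}{
$Z_{j+1}\leftarrow T_s\,\cH\big(x_j+\tA^*(y-Ax_j)\big)$\;
$x_{j+1}\leftarrow\cH^\dagger Z_{j+1}$\;
}
\end{algorithm}

An iteration takes $O(\ln^dn)$ singular value decompositions of matrices of order at most $n^d$.

\begin{theorem}
\label{thm:pursuit}
Suppose that $\theta_{2s}\le1/4$ for either lifting. Let $x\in\Sigma_s$ and $y=Ax+z$. Then
\[
\norm{x_j-x}_w\le2^{-j}\norm{x}_w+4\zeta(z),
\]
where $\zeta(z)$ is the supremum of $|\langle\cH^*Z,\tA^*z\rangle|$ over all $Z$ of block rank at most $2s$ with $\norm{Z}_F\le1$. Moreover, $4\zeta(z)\le5\norm{z}_{\nu,w}$.
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:rec}.
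\end{IEEEproof}

\subsection{Nuclear Norm Minimization}

The same property controls the convex program of \cite{CC}, including for signals that only approximately fit the model.

\begin{theorem}
\label{thm:nuc}
Suppose that $\theta_s\le1/64$ for the plain lifting. Let $x\in\C^\Gamma$ be arbitrary, and let $y=Ax+z$ with $\norm{z}_{\nu,b}\le\epsilon$. Every minimizer $\widehat x$ of $\norm{H(x')}_*$ subject to $\norm{Ax'-y}_{\nu,b}\le\epsilon$ satisfies
\[
\norm{H(\widehat x)-H(x)}_F\le4\epsilon+\frac1{2\sqrt s}\sum_{i>s}\sigma_i(H(x)).
\]
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:rec}.
\end{IEEEproof}

\section{Restricted Biorthogonality Property}
\label{sec:rbop}

\subsection{General Estimate}

We partition $\Gamma$ into cells. In one dimension, for each scale $\ell\in\{1,2,4,\ldots,n\}$, the left cell is $\{t:\ell/2<t\le\ell\}$ and the right cell is $\{t\ne n:\ell/2<2n-t\le\ell\}$. The local coordinate is $\bar t=t-1$ on a left cell and $\bar t=2n-1-t$ on a right cell.

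A cell $Q\subset\Gamma$ is a product of one-dimensional cells, of scales $\ell_1,\ldots,\ell_d$. Put
\[
L_Q=\prod_i\ell_i,\qquad g_Q=\sum_{B:\,B\cap Q\ne\emptyset}\gamma_B,\qquad G_Q=\prod_i\mathbb Z_{2\ell_i}.
\]
For $\xi\in G_Q$ and $t\in Q$, let $\chi_\xi(t)=\exp(\pi\ii\sum_i\xi_i\bar t_i/\ell_i)$.

The following deterministic statement transfers the problem to a grid.

\begin{proposition}
\label{prop:local}
For either lifting, let $Z$ have block rank at most $r$. There are numbers $e_Q\ge0$ with $\sum_Qe_Q^2\le4^d\norm{Z}_F^2$ such that, on each cell $Q$,
\[
(\cH^*Z)(t)=\sqrt{g_Q}\;e_Q\sum_{\xi\in G_Q}f_Q(\xi)\chi_\xi(t),\qquad\norm{f_Q}_2\le1,\quad\norm{f_Q}_1\le\sqrt{2^dr}.
\]
\end{proposition}
\begin{IEEEproof}
See Appendix~\ref{app:local}.
\end{IEEEproof}

The density $\nu$ gives every cell about the same number of samples. Applying an on-grid estimate in each cell yields the RBOP.

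\begin{theorem}
\label{thm:rbop}
Let $\delta,\eta\in(0,1)$ and
\[
m\ge C\delta^{-2}r(\ln n)^d\left[\ln^2(2r/\delta)\ln n+\ln(1/\eta)\right].
\]
With probability at least $1-\eta$, we have $\theta_r\le\delta$ for both liftings, and every cell receives at most $2m/W$ samples.
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:rbop}.
\end{IEEEproof}

\subsection{Case I: The Multiscale Lifting}

Apply Theorem~\ref{thm:rbop} with $r=2s$ and $\delta=1/64$. For $x\in\Sigma_s$ and $Z=Z'=\cH x$, the form (\ref{eq:form}) equals $\norm{Ax}_\nu^2-\norm{x}_2^2$. This proves the first part of Theorem~\ref{thm:main}. The second part is Theorem~\ref{thm:pursuit} with $w\equiv1$.

\begin{remark}
Let $x$ be any fixed array and let $x^\star$ be a nearest point of $\Sigma_s$. Regard $z=A(x-x^\star)$ as noise. Since $\E\norm{z}_\nu^2=\norm{x-x^\star}_2^2$, Markov's inequality gives $\limsup_j\norm{x_j-x}_2\le C\norm{x-x^\star}_2$ with probability at least $0.9-\eta$.
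\end{remark}

For random noise, the error also decreases with the number of samples.

\begin{corollary}
\label{cor:gauss}
In the setting of Theorem~\ref{thm:main}, let the $z_k$ be independent circular complex Gaussian variables of variance $\sigma^2$, independent of the sampling points. With probability at least $1-2\eta$, for all $x\in\Sigma_s$,
\[
\limsup_{j\to\infty}\frac{\norm{x_j-x}_2^2}{|\Gamma|}\le C\sigma^2\,\frac{s(\ln n)^d\ln(n/\eta)}{m}.
\]
\end{corollary}
\begin{IEEEproof}
See Appendix~\ref{app:gauss}.
\end{IEEEproof}

\subsection{Case II: The Plain Lifting}

On the same event, Theorem~\ref{thm:nuc} applies. Taking $\epsilon=0$ and $x\in\Sigma_s$ gives the third part of Theorem~\ref{thm:main} and completes its proof.

In particular, for $d=1$, one random set of $O(s\ln^2(2s)\ln^2n)$ entries suffices to complete every $n\times n$ Hankel matrix of rank at most $s$ by convex programming. Reversing the columns gives the same statement for Toeplitz matrices.

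\subsection{A Lower Bound}

The $d+1$ logarithms of $n$ are necessary for the model (\ref{eq:model}), in which damping is allowed.

\begin{theorem}
\label{thm:lower}
Let $2^{d+1}\le s\le\sqrt n$. Suppose that $\rho:\Gamma\to[0,\infty)$ satisfies
\[
\tfrac12\norm{x}_2^2\le\sum_t\rho(t)|x(t)|^2\le\tfrac32\norm{x}_2^2
\]
for every $x$ of the form (\ref{eq:model}). Then $\rho$ is nonzero at no fewer than $c\,s\ln^{d+1}n$ points.
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:lower}.
\end{IEEEproof}

\section{Recovery in Sublinear Time}
\label{sec:fast}

Algorithm~\ref{alg} processes the whole array. To use a sparse Fourier transform instead, we need sparsity with an exponentially small error, which is stronger than the compressibility in Proposition~\ref{prop:local}. For an integer $r\ge1$, define the window
\[
\psi(t)=\sum_{k>2r}\binom{4r}{k}(\cos^2\pi t)^k(\sin^2\pi t)^{4r-k}.
\]
It is a $1$-periodic trigonometric polynomial of degree at most $4r$, with values in $[0,1]$. It is also a binomial tail probability, so Hoeffding's inequality gives
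\begin{equation}
1-\psi(t)\le2^{-r}\quad\text{for }|t|\le\tfrac18,\qquad\qquad\psi(t)\le2^{-r}\quad\text{for }\tfrac38\le|t|\le\tfrac12.
\label{eq:window}
\end{equation}

\begin{proposition}
\label{prop:sparse}
Let $f$ be as in Theorem~\ref{thm:fast} and let $I=[-\frac12,\frac12]$. There is a $1$-periodic trigonometric polynomial $q$, with at most $144\,sr^2$ terms and degree at most $C4^r(F+s^2)^2$, such that
\[
\norm{\psi f-q}_{L_2(I)}\le4\cdot2^{-r}\norm{f}_{L_2(I)}.
\]
\end{proposition}
\begin{IEEEproof}
See Appendix~\ref{app:sparse}.
\end{IEEEproof}

Windowing each exponential separately would give an error proportional to $\sum_j|c_j|$, which is not controlled by $\norm{f}_{L_2(I)}$. Proposition~\ref{prop:sparse} holds however much the terms cancel. Theorem~\ref{thm:fast} follows by running an on-grid sparse Fourier transform on logarithmically many intervals; see Appendix~\ref{app:fast}.

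\begin{remark}
The algorithm of \cite{CKPS} returns a single exponential sum with $\mathrm{poly}(s,\ln(1/\epsilon))$ terms, whereas $\widehat f$ is defined piecewise. To obtain an output of their form, run their algorithm on $\widehat f$, regarded as a noisy version of $f$. This takes time polynomial in $s$ and the logarithmic parameters, and uses no further samples of $y$.
\end{remark}

\section{Conclusion}
\label{sec:conc}

With a variable sampling density, sums of exponentials can be recovered from nearly as few samples as vectors that are sparse in a basis. The recovery is uniform, stable, and efficient, and it requires neither separation nor incoherence.

The guarantees concern the signal on the observation window. Close frequencies cannot be identified stably from noisy data, and our estimates need not be sums of exactly $s$ exponentials. The factor $\ln^2(2s)$ between the upper and lower bounds comes from the on-grid estimate. For flat orthogonal transforms, that factor was recently reduced to $\ln(2s)$ \cite{BIK}. Any corresponding improvement of Lemma~\ref{lem:bdjr} would carry over to Theorem~\ref{thm:main}.

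\appendix
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

\subsection{Preliminaries for the Appendix}

We use the following published results.

\begin{lemma}[{\cite[Theorem~1.1]{BDJR}}]
\label{lem:bdjr}
There are absolute constants $c_0,C_0>0$ with the following property. Let $X_1,\ldots,X_M$ be independent copies of a random vector $X\in\C^N$ with $\norm{X}_\infty\le K$. Let $T\subset\{f:\norm{f}_1\le\sqrt S\}$, where $K,S\ge1$. Suppose that $0<\delta<c_0$ and
\[
M\ge C_0K^2\delta^{-2}S\ln(eN)\ln^2(SK^2/\delta).
\]
Then, with probability at least $1-2\exp(-c_0\delta^2M/(SK^2))$,
\[
\sup_{f\in T}\Big|\frac1M\sum_{k=1}^M|\langle X_k,f\rangle|^2-\E|\langle X,f\rangle|^2\Big|\le C_0\delta\Big(1+\sup_{f\in T}\E|\langle X,f\rangle|^2\Big).
\]
\end{lemma}

\begin{lemma}[\cite{HIKP}]
\label{lem:sfft}
Let $M$ be a power of two and let $K\le M$. There is a randomized algorithm with query access to $Y\in\C^M$ that runs in time $O(K\ln^2M)$ and lists the nonzero discrete Fourier coefficients of a vector $P$. With probability at least $2/3$,
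\[
\norm{P-Y}_2\le C\min_{Y'}\norm{Y-Y'}_2+M^{-1}\norm{Y}_2,
\]
where $Y'$ ranges over the vectors with at most $K$ nonzero discrete Fourier coefficients.
\end{lemma}

\begin{lemma}[\cite{Erd}]
\label{lem:nik}
If $f$ is a sum of $s$ exponentials with real frequencies and $I$ is an interval of length one, then $\max_I|f|\le Cs\norm{f}_{L_2(I)}$.
\end{lemma}

We also record some facts about the cells.

\begin{lemma}
\label{lem:cells}
For either lifting, every cell $Q$, and every $t\in Q$,
\[
4^{-d}\le W\nu(Q)\le1,\qquad\frac1{\nu(t)}\le WL_Q,\qquad L_Q\,g_Q\le2^dw(t).
\]
Moreover, $\sum_QL_Q\le(4n)^d$.
\end{lemma}
\begin{IEEEproof}
All quantities factor over the coordinates, so take $d=1$. On a cell of scale $\ell$ we have $\ell/2<b(t)\le\ell$. The cell has one point if $\ell=1$, and between $\ell/4$ and $\ell/2$ points otherwise. This gives the first two claims.

For the plain lifting, $g_Q=1$ and $\ell\le2b(t)$. For the multiscale lifting, a block that meets the cell is anchored at the same end and has $p\ge\ell/2$. Hence $g_Q\le2/\ell$ by (\ref{eq:gamma}). Finally, the scales at each end sum to less than $2n$.
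\end{IEEEproof}

\subsection{Proofs of Theorems~\ref{thm:pursuit} and \ref{thm:nuc}}
\label{app:rec}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:pursuit}]
Put $Z_0=0$ and $\Delta_j=Z_j-\cH x$. Then $\Delta_j$ has block rank at most $2s$, and $x_j-x=\cH^\dagger\Delta_j$. The argument of $T_s$ in iteration $j$ is $\cH x+E_j$, where
\[
E_j=\cH(I-\tA^*A)\cH^\dagger\Delta_j+\cH\tA^*z.
\]
Since $\cH x$ has block rank at most $s$, the definition of $T_s$ gives $\norm{\Delta_{j+1}-E_j}_F\le\norm{E_j}_F$. Expanding the square,
\[
\norm{\Delta_{j+1}}_F^2\le2\,\mathrm{Re}\langle\Delta_{j+1},E_j\rangle\le2\norm{\Delta_{j+1}}_F\big(\theta_{2s}\norm{\Delta_j}_F+\zeta(z)\big).
\]
Thus $\norm{\Delta_{j+1}}_F\le\frac12\norm{\Delta_j}_F+2\zeta(z)$. The first claim follows because $\norm{\Delta_0}_F=\norm{x}_w$ and $\norm{x_j-x}_w\le\norm{\Delta_j}_F$.

Now let $Z$ be as in the definition of $\zeta$, and put $u=\cH^*Z$. We have $\sum_t|u|^2/w=\norm{\cH^\dagger Z}_w^2\le1$. By (\ref{eq:form}), $\sum_t\rho|u|^2/w\le5/4$. The Cauchy--Schwarz inequality gives
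\[
|\langle u,\tA^*z\rangle|=\Big|\sum_k\frac{\overline{u(\omega_k)}z_k}{m\nu(\omega_k)}\Big|\le\sqrt{5/4}\,\norm{z}_{\nu,w},
\]
and $4\sqrt{5/4}<5$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:nuc}]
Let $X=H(x)$, $v=\widehat x-x$, $Z=H(v)$, and $\tau=\sum_{i>s}\sigma_i(X)$. Let $P$ and $P'$ be the orthogonal projectors onto the ranges of $T_sX$ and $(T_sX)^*$. Put $Z^\perp=(I-P)Z(I-P')$ and $Z^\circ=Z-Z^\perp$. Then $Z^\circ$ has rank at most $2s$, and $\norm{Z^\circ}_F\le\norm{Z}_F$.

The nuclear norm is additive on $T_sX$ and $Z^\perp$. Since $x$ is feasible,
\[
\norm{T_sX}_*+\tau\ge\norm{X+Z}_*\ge\norm{T_sX}_*+\norm{Z^\perp}_*-\tau-\norm{Z^\circ}_*.
\]
Hence $\norm{Z}_*\le2\tau+2\sqrt{2s}\norm{Z}_F$.

Split the singular value decomposition of $Z$ into consecutive groups $Z^{(1)},Z^{(2)},\ldots$ of $s$ terms, in decreasing order. Since $\norm{Z^{(i+1)}}_F\le\norm{Z^{(i)}}_*/\sqrt s$,
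\[
S:=\sum_i\norm{Z^{(i)}}_F\le\norm{Z}_F+\frac{\norm{Z}_*}{\sqrt s}\le4\norm{Z}_F+\frac{2\tau}{\sqrt s}.
\]
At $Z'=Z$, the form (\ref{eq:form}) equals $\norm{Av}_{\nu,b}^2-\norm{Z}_F^2$. By sesquilinearity, its modulus is at most $\theta_sS^2$. Since $\norm{Av}_{\nu,b}\le2\epsilon$, we get $\norm{Z}_F\le2\epsilon+S/8$. Substituting the bound on $S$ proves the claim.
\end{IEEEproof}

\subsection{Proof of Proposition~\ref{prop:local}}
\label{app:local}

Fix a cell $Q$ and a block $B$ that meets it. In each coordinate, $B$ is anchored at the end where $Q$ lies. In each coordinate where this is the right end, replace $a_i,a_i'$ by $p_i-1-a_i$ and $p_i-1-a_i'$. This permutes the rows and columns of $Z_B$. In the new indices,
\begin{equation}
(H_B^*Z_B)(t)=\sum_{a+a'=\bar t}(Z_B)_{a,a'},\qquad t\in Q.
\label{eq:anti}
\end{equation}

\textit{Step 1: localization.}
For $t\in Q$ we have $\lfloor\ell_i/2\rfloor\le\bar t_i<\ell_i$. Every entry used in (\ref{eq:anti}) therefore satisfies
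\begin{equation}
\lfloor\ell_i/4\rfloor\le\max(a_i,a_i')<\ell_i\qquad\text{for all }i.
\label{eq:L}
\end{equation}
Let $Y_{B,Q}$ be obtained from $Z_B$ by setting to zero all entries that violate (\ref{eq:L}). Then (\ref{eq:anti}) also holds with $Y_{B,Q}$ on the right.

For each $i$, the pairs $(a_i,a_i')$ in (\ref{eq:L}) form a disjoint union of at most two product sets. So $Y_{B,Q}$ is a sum of at most $2^d$ zero-padded submatrices of $Z_B$, and its rank is at most $2^dr$.

For a given entry and a given choice of ends, (\ref{eq:L}) allows at most two values of each $\ell_i$. Each entry of $Z_B$ is thus retained for at most $4^d$ cells. Setting
\[
e_Q^2=\sum_{B:\,B\cap Q\ne\emptyset}\norm{Y_{B,Q}}_F^2,
\]
we obtain $\sum_Qe_Q^2\le4^d\norm{Z}_F^2$.

\textit{Step 2: Fourier expansion.}
By adding or deleting zero rows and columns, regard $Y=Y_{B,Q}$ as indexed by $G_Q\times G_Q$. On its support, $a_i+a_i'<2\ell_i$, so addition modulo $2\ell_i$ agrees with addition of integers. Let $U$ be the unitary discrete Fourier matrix of $G_Q$. Fourier inversion in (\ref{eq:anti}) gives $(H_B^*Z_B)(t)=\sum_\xi c_B(\xi)\chi_\xi(t)$ on $Q$, where
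\[
c_B(\xi)=\frac1{|G_Q|}\sum_{a,a'}Y_{a,a'}\exp\Big(-\pi\ii\sum_i\frac{\xi_i(a_i+a_i')}{\ell_i}\Big)=(UYU^{T})_{\xi,\xi}.
\]
The matrix $UYU^T$ has the same singular values as $Y$. The $\ell_2$ and $\ell_1$ norms of the diagonal of a matrix are at most its Frobenius and nuclear norms, respectively. Therefore
\[
\norm{c_B}_2\le\norm{Y}_F,\qquad\norm{c_B}_1\le\norm{Y}_*\le\sqrt{2^dr}\,\norm{Y}_F.
\]

\textit{Step 3: summation over blocks.}
On $Q$, the function $\cH^*Z$ has the coefficient vector $c=\sum_B\sqrt{\gamma_B}\,c_B$, where $B$ ranges over the blocks that meet $Q$. By the Cauchy--Schwarz inequality, $\sum_B\sqrt{\gamma_B}\norm{Y_{B,Q}}_F\le\sqrt{g_Q}\,e_Q$. Take $f_Q=c/(\sqrt{g_Q}\,e_Q)$, or $f_Q=0$ if $e_Q=0$.
\hfill$\blacksquare$

\subsection{Proof of Theorem~\ref{thm:rbop}}
\label{app:rbop}

Fix a lifting and a cell $Q$. For $t\in Q$, define
\[
X(t)=\Big(\frac{\nu(Q)\,g_Q}{\nu(t)\,w(t)}\Big)^{1/2}\big(\overline{\chi_\xi(t)}\big)_{\xi\in G_Q}.
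\]
By Lemma~\ref{lem:cells}, $\norm{X(t)}_\infty^2\le L_Qg_Q/w(t)\le2^d$. Let
\[
T=\{f\in\C^{G_Q}:\ \norm{f}_2\le1,\ \norm{f}_1\le\sqrt{2^{d+1}r}\}.
\]
Let $\mu(f)$ be the mean of $|\langle X(t),f\rangle|^2$ when $t$ has the conditional law $\nu(\cdot\mid Q)$. By Lemma~\ref{lem:cells} and Parseval's identity on $G_Q$,
\[
\mu(f)=\sum_{t\in Q}\frac{g_Q}{w(t)}\Big|\sum_\xi f(\xi)\chi_\xi(t)\Big|^2\le\frac{2^d}{L_Q}\,|G_Q|=4^d,\qquad f\in T.
\]

Let $m_Q$ be the number of samples in $Q$. Let $\widehat\mu(f)$ be the average of $|\langle X(\omega_k),f\rangle|^2$ over these samples. Put $\delta'=c\delta$ with $c$ small. Since $\nu(Q)\ge4^{-d}/W$, the hypothesis gives
\[
m\nu(Q)\ge C'\delta^{-2}r\left[\ln^2(2r/\delta)\ln n+\ln(1/\eta)\right],
\]
where $C'$ can be made as large as needed. By the Chernoff bound,
\begin{equation}
|m_Q-m\nu(Q)|\le\delta'm\nu(Q)
\label{eq:count}
\end{equation}
except with probability $2\exp(-\delta'^2m\nu(Q)/3)$.

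Condition on the set of indices $k$ with $\omega_k\in Q$, and assume (\ref{eq:count}). These samples are independent with law $\nu(\cdot\mid Q)$. Apply Lemma~\ref{lem:bdjr} with $K^2=2^d$, $S=2^{d+1}r$, and $N=|G_Q|\le(2n)^d$. It gives
\begin{equation}
\sup_{f\in T}|\widehat\mu(f)-\mu(f)|\le C\delta'
\label{eq:dev}
\end{equation}
except with probability $2\exp(-c\delta'^2m\nu(Q)/r)$. There are at most $(4n)^d$ cells. For $C'$ large, (\ref{eq:count}) and (\ref{eq:dev}) therefore hold for all cells and both liftings with probability at least $1-\eta$. On this event, $m_Q\le2m\nu(Q)\le2m/W$.

Let $Z$ have block rank at most $2r$ and let $u=\cH^*Z$. Proposition~\ref{prop:local} provides numbers $e_Q$ and vectors $f_Q\in T$. By the definition of $X$,
\[
\sum_{t\in Q}(\rho(t)-1)\frac{|u(t)|^2}{w(t)}=e_Q^2\Big[\frac{m_Q}{m\nu(Q)}\,\widehat\mu(f_Q)-\mu(f_Q)\Big].
\]
The bracket has modulus at most $C\delta'$. Summing over the cells, and taking the constant in $\delta'$ small enough, we obtain
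\[
\Big|\sum_{t\in\Gamma}(\rho(t)-1)\frac{|u(t)|^2}{w(t)}\Big|\le\delta\norm{Z}_F^2.
\]

Finally, let $Z,Z'$ have norm one and block rank at most $r$. Multiply $Z'$ by a phase so that (\ref{eq:form}) is real. The form is Hermitian and $Z\pm Z'$ have block rank at most $2r$. By polarization, its modulus is at most
\[
\frac\delta4\big(\norm{Z+Z'}_F^2+\norm{Z-Z'}_F^2\big)=\delta.
\]
\hfill$\blacksquare$

\subsection{Proof of Corollary~\ref{cor:gauss}}
\label{app:gauss}

Condition on sampling points for which the conclusion of Theorem~\ref{thm:rbop} holds with $r=2s$ and $\delta=1/64$. For each cell $Q$ and each $\xi\in G_Q$, let
\[
N_{Q,\xi}=\sum_{k:\,\omega_k\in Q}\frac{\overline{\chi_\xi(\omega_k)}\,z_k}{m\nu(\omega_k)}.
\]
This variable is Gaussian. By Lemma~\ref{lem:cells}, its variance is at most $\sigma^2m_Q(WL_Q/m)^2\le2\sigma^2WL_Q^2/m$. There are at most $(8n)^d$ pairs $(Q,\xi)$. With probability at least $1-\eta$, all of them satisfy
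\[
|N_{Q,\xi}|\le C\sigma L_Q\sqrt{W\ln(n/\eta)/m}.
\]
Let $Z$ have block rank at most $2s$ and $\norm{Z}_F\le1$. Using Proposition~\ref{prop:local} and $g_Q\le2^d/L_Q$,
\[
|\langle\cH^*Z,\tA^*z\rangle|\le\sum_Q\sqrt{g_Q}\,e_Q\norm{f_Q}_1\max_\xi|N_{Q,\xi}|\le C\sigma\sqrt{\frac{sW\ln(n/\eta)}m}\sum_Qe_Q\sqrt{L_Q}.
\]
By the Cauchy--Schwarz inequality, the last sum is at most $2^d(4n)^{d/2}\le C|\Gamma|^{1/2}$. This bounds $\zeta(z)$, and Theorem~\ref{thm:pursuit} completes the proof.
\hfill$\blacksquare$

\subsection{Proof of Theorem~\ref{thm:lower}}
\label{app:lower}

Let $k=\lfloor s/2^{d+1}\rfloor\ge1$. Fix powers of two $\ell_1,\ldots,\ell_d\in[n^{3/4},n]$ and put $L=\prod_i\ell_i$. For a $2k$-sparse vector $v$ indexed by $\prod_i\mathbb Z_{\ell_i}$, define
\[
p_v(t)=\sum_\xi v(\xi)e^{2\pi\ii\sum_i\xi_it_i/\ell_i},\qquad h(t)=\prod_i\big(e^{-t_i/\ell_i}-e^{-2t_i/\ell_i}\big),\qquad h_0(t)=\prod_ie^{-t_i/(2\ell_i)}.
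\]
Both $hp_v$ and $h_0p_v$ have the form (\ref{eq:model}). The sum of $|p_v|^2$ over a period is $L\norm{v}_2^2$. The period $\prod_i[\ell_i,2\ell_i)$ lies in $\Gamma$, and $h\ge c$ on it. Also, $h_0$ decays geometrically from period to period. Hence
\[
\norm{hp_v}_2^2\ge cL\norm{v}_2^2,\qquad\norm{h_0p_v}_2^2\le CL\norm{v}_2^2.
\]

For $R\ge1$, let $\Gamma_\ell=\{t\in\Gamma:\ell_i/R\le t_i\le R\ell_i\text{ for all }i\}$. The ratio $h^2/h_0^2$ is a product of factors $e^{-u}(1-e^{-u})^2\le\min(e^{-u},u^2)$, with $u=t_i/\ell_i$. It is thus at most $1$ everywhere, and at most $1/R$ outside $\Gamma_\ell$. Apply the lower hypothesis to $hp_v$ and the upper hypothesis to $h_0p_v$. For a sufficiently large constant $R$, we obtain
\begin{equation}
c\norm{v}_2^2\le\frac1L\sum_{t\in\Gamma_\ell}\rho(t)|h(t)p_v(t)|^2\le C\norm{v}_2^2.
\label{eq:bilip}
\end{equation}

Let $m_\ell$ be the number of points of $\Gamma_\ell$ where $\rho\ne0$. The middle of (\ref{eq:bilip}) is the squared norm of a linear image of $v$ in $\C^{m_\ell}$. An $L$-element set has at least $(L/4k)^{k/2}$ subsets of size $k$ whose pairwise intersections have fewer than $k/2$ elements \cite[Lemma~10.12]{FR}. Their normalized indicators are unit vectors at mutual distance at least one. By (\ref{eq:bilip}), their images are $c$-separated and lie in a ball of radius $C$. Comparing volumes gives
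\[
m_\ell\ge ck\ln(L/4k)\ge cs\ln n,
\]
because $L\ge n^{3/4}$ and $4k\le\sqrt n$.

There are at least $(\frac14\log_2n)^d$ choices of $(\ell_1,\ldots,\ell_d)$. Each point lies in at most $(1+2\log_2R)^d$ of the sets $\Gamma_\ell$. Summing over the choices proves the theorem.
\hfill$\blacksquare$

\subsection{Proof of Proposition~\ref{prop:sparse}}
\label{app:sparse}

Unmarked norms of functions are in $L_2(I)$. Let $V$ be the span of the exponentials in $f$. It has dimension at most $s$ and is invariant under translation and differentiation.

\textit{Step 1: a reproducing filter.}
Let $\beta=1/(8r)$. Take an orthonormal basis $(v_j)$ of the restriction of $V$ to $L_2[0,\beta]$, and extend each $v_j$ by zero. Define
\[
\varphi(\tau)=\frac1\beta\sum_j\int v_j(a)\overline{v_j(a-\tau)}\,da,
\]
which is supported in $[-\beta,\beta]$. For $a\in[0,\beta]$ and $t\in\mathbb R$, expand the translate $a'\mapsto f(t-a+a')$ in this basis and evaluate at $a'=a$. This gives
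\[
f(t)=\sum_jv_j(a)\int\overline{v_j(a')}f(t-a+a')\,da'.
\]
Averaging over $a\in[0,\beta]$ shows that $f=\varphi*f$ on $\mathbb R$.

The Fourier transform of $\varphi$ at an integer $k$ is $\widehat\varphi(k)=\beta^{-1}\sum_j|\widehat v_j(k)|^2$. Bessel's inequality on $[0,\beta]$ and Parseval's identity on $[0,1]$ give, respectively,
\[
0\le\widehat\varphi(k)\le1,\qquad\sum_{k\in\mathbb Z}\widehat\varphi(k)\le s/\beta=8rs.
\]
Thus $E=\{k:\widehat\varphi(k)>1/2\}$ has at most $16rs$ elements.

\textit{Step 2: high frequencies.}
Let $D$ be differentiation on $V$, with the inner product of $L_2(I)$. The quadratic form of $D+D^*$ is $v\mapsto|v(\frac12)|^2-|v(-\frac12)|^2$. So $D+D^*$ has rank at most two and, by Lemma~\ref{lem:nik}, norm at most $Cs^2$.

In a Schur basis, $D=\Lambda+N$, where $\Lambda$ is a purely imaginary diagonal matrix of norm at most $2\pi F$ and $N$ is strictly upper triangular. Then $D+D^*=N+N^*$, so $\norm{N}_F\le Cs^2$. It follows that $\norm{f'}\le C(F+s^2)\norm{f}$.

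Let $f^\circ$ be the $1$-periodic extension of $f|_I$, with Fourier coefficients $\alpha_k$. Its variation over a period, including the jump, is at most $2\norm{f'}$. Hence $|\alpha_k|\le\norm{f'}/(\pi|k|)$ for $k\ne0$. For a suitable $K_0\le C4^r(F+s^2)^2$, we get
\[
\sum_{|k|>K_0}|\alpha_k|^2\le4^{-r}\norm{f}^2.
\]

\textit{Step 3: iterating the filter.}
Let $u$ be the convolution of $f^\circ$ with $r$ copies of $\varphi$. Its Fourier coefficients are $\widehat\varphi(k)^r\alpha_k$, so $\norm{u}\le\norm{f}$. The iterated filter reproduces $f$ and is supported in $[-\frac18,\frac18]$. Therefore $u=f$ on $[-\frac38,\frac38]$, and (\ref{eq:window}) gives
\[
\norm{\psi(f-u)}\le2\cdot2^{-r}\norm{f}.
\]
Let $u_0$ be the part of $u$ with frequencies in $E\cap[-K_0,K_0]$. Outside $E$ we have $\widehat\varphi(k)^r\le2^{-r}$. Together with Step~2, this gives $\norm{u-u_0}\le2\cdot2^{-r}\norm{f}$.

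The polynomial $q=\psi u_0$ satisfies the required estimate. It has at most $16rs(8r+1)\le144sr^2$ terms and degree at most $K_0+4r$.
\hfill$\blacksquare$

\subsection{Proof of Theorem~\ref{thm:fast}}
\label{app:fast}

Let $r=\lceil\log_2(1/\epsilon)\rceil$ and $K=144sr^2$. Let $M$ be the least power of two that exceeds $K$, $2^r$, and twice the degree bound in Proposition~\ref{prop:sparse}. Then $\ln M=O(\ln(s(F+2)/\epsilon))$.

\textit{One interval.}
Take any subinterval of $[0,1]$ and rescale it to $I=[-\frac12,\frac12]$. The rescaled frequencies remain in $[-F,F]$. Let $q$ be given by Proposition~\ref{prop:sparse}, and put
\[
\Delta=\norm{g}_{L_2(I)}+\epsilon\norm{f}_{L_2(I)}.
\]
Then $\norm{\psi y-q}_{L_2(I)}\le4\Delta$ and $M^{-1}\norm{\psi y}_{L_2(I)}\le\Delta$.

Choose $\tau$ uniformly in $[0,1/M)$. Let $\norm{\cdot}_\tau$ be the root mean square over the grid $\{-\frac12+\tau+j/M:0\le j<M\}$. Every fixed $h\in L_2(I)$ satisfies $\E\norm{h}_\tau^2=\norm{h}_{L_2(I)}^2$. By Markov's inequality, with probability at least $0.95$,
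\[
\norm{\psi y-q}_\tau+M^{-1}\norm{\psi y}_\tau\le C\Delta.
\]

Apply Lemma~\ref{lem:sfft} to the values of $\psi y$ on this grid. Each query costs one evaluation of $y$ and $r^{O(1)}$ operations. Interpret the output as a trigonometric polynomial $p$ with integer frequencies in $[-M/2,M/2)$. With probability at least $0.6$, we have $\norm{p-q}_\tau\le C\Delta$. The frequencies of $q$ lie in the same range, so $\norm{p-q}_{L_2(I)}=\norm{p-q}_\tau$.

Repeat the procedure independently $T$ times. With probability at least $1-e^{-cT}$, more than half of the outputs are within $C\Delta$ of $q$. Select the output that is the center of the smallest ball containing more than half of the outputs, computing distances by Parseval's identity. This ball has radius at most $2C\Delta$ and contains a good output. The selected $p$ is therefore within $3C\Delta$ of $q$. By (\ref{eq:window}) and Proposition~\ref{prop:sparse},
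\begin{equation}
\norm{p-f}_{L_2[-1/8,1/8]}\le C\big(\norm{g}_{L_2(I)}+\epsilon\norm{f}_{L_2(I)}\big).
\label{eq:core}
\end{equation}
This inequality is unchanged when the rescaling is undone.

\textit{All intervals.}
Let $a$ run through $\frac14,\frac18,\ldots$, stopping at the first value that is at most $\epsilon^2/s^2$. Divide each $[a,2a]$ into four equal pieces. Each piece is the middle quarter of an interval of length $a$ contained in $[5a/8,19a/8]\subset[0,1]$. Include also the reflections of these intervals about $\frac12$. There are $O(\ln(s/\epsilon))$ enlarged intervals, and their overlap is bounded by an absolute constant.

Run the procedure above on each enlarged interval, with $T=O(\ln(s/\epsilon))$, so that all runs succeed with probability at least $0.9$. On each piece, let $\widehat f$ be the corresponding polynomial $p$. On the two remaining end segments, let $\widehat f=0$. These segments have total length at most $2\epsilon^2/s^2$. By Lemma~\ref{lem:nik}, they contribute at most $C\epsilon\norm{f}_{L_2[0,1]}$ to the error. Squaring (\ref{eq:core}) and summing over the pieces gives the stated error bound.

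The algorithm calls Lemma~\ref{lem:sfft} a total of $O(\ln^2(s/\epsilon))$ times. Each call, and each distance computation, costs $s\,(r\ln M)^{O(1)}$ operations. This gives the stated numbers of samples and operations.
\hfill$\blacksquare$

\begin{thebibliography}{99}
\bibitem{LBJ} K. Lee, Y. Bresler, and M. Junge, ``Oblique pursuits for compressed sensing,'' arXiv:1207.2681, 2012.
\bibitem{TBSR} G. Tang, B. N. Bhaskar, P. Shah, and B. Recht, ``Compressed sensing off the grid,'' \emph{IEEE Trans. Inf. Theory}, vol. 59, 2013.
\bibitem{CC} Y. Chen and Y. Chi, ``Robust spectral compressed sensing via structured matrix completion,'' \emph{IEEE Trans. Inf. Theory}, vol. 60, 2014.
\bibitem{YKJL} J. C. Ye, J. M. Kim, K. H. Jin, and K. Lee, ``Compressive sampling using annihilating filter-based low-rank interpolation,'' \emph{IEEE Trans. Inf. Theory}, vol. 63, 2017.
\bibitem{CWW} J.-F. Cai, T. Wang, and K. Wei, ``Fast and provable algorithms for spectrally sparse signal reconstruction via low-rank Hankel matrix completion,'' \emph{Appl. Comput. Harmon. Anal.}, vol. 46, 2019.
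\bibitem{Yi} J. Yi \emph{et al.}, ``Separation-free super-resolution from compressed measurements is possible: an orthonormal atomic norm minimization approach,'' \emph{Inf. Inference}, 2023.
\bibitem{CQXY} J.-F. Cai, X. Qu, W. Xu, and G.-B. Ye, ``Robust recovery of complex exponential signals from random Gaussian projections via low rank Hankel matrix reconstruction,'' \emph{Appl. Comput. Harmon. Anal.}, vol. 41, 2016.
\bibitem{CKPS} X. Chen, D. M. Kane, E. Price, and Z. Song, ``Fourier-sparse interpolation without a frequency gap,'' in \emph{Proc. FOCS}, 2016.
\bibitem{CP} X. Chen and E. Price, ``Active regression via linear-sample sparsification,'' in \emph{Proc. COLT}, 2019.
\bibitem{SSWZ} Z. Song, B. Sun, O. Weinstein, and R. Zhang, ``Quartic samples suffice for Fourier interpolation,'' in \emph{Proc. FOCS}, 2023.
\bibitem{AKM} H. Avron, M. Kapralov, C. Musco, C. Musco, A. Velingker, and A. Zandieh, ``A universal sampling method for reconstructing signals with simple Fourier transforms,'' in \emph{Proc. STOC}, 2019.
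\bibitem{Liu} Y.-K. Liu, ``Universal low-rank matrix recovery from Pauli measurements,'' in \emph{Proc. NIPS}, 2011.
\bibitem{BDJR} S. Brugiapaglia, S. Dirksen, H. C. Jung, and H. Rauhut, ``Sparse recovery in bounded Riesz systems with applications to numerical methods for PDEs,'' \emph{Appl. Comput. Harmon. Anal.}, vol. 53, 2021.
\bibitem{HR} I. Haviv and O. Regev, ``The restricted isometry property of subsampled Fourier matrices,'' arXiv:1507.01768, 2015.
\bibitem{Cad} J. A. Cadzow, ``Signal enhancement: a composite property mapping algorithm,'' \emph{IEEE Trans. Acoust., Speech, Signal Process.}, vol. 36, 1988.
\bibitem{JMD} P. Jain, R. Meka, and I. S. Dhillon, ``Guaranteed rank minimization via singular value projection,'' in \emph{Proc. NIPS}, 2010.
\bibitem{RFP} B. Recht, M. Fazel, and P. A. Parrilo, ``Guaranteed minimum-rank solutions of linear matrix equations via nuclear norm minimization,'' \emph{SIAM Rev.}, vol. 52, 2010.
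\bibitem{HJNO} Z. Harchaoui, A. Juditsky, A. Nemirovski, and D. Ostrovsky, ``Adaptive recovery of signals by convex optimization,'' in \emph{Proc. COLT}, 2015.
\bibitem{Ost} D. M. Ostrovskii, ``Near-optimal and tractable estimation under shift-invariance,'' arXiv preprint, 2024.
\bibitem{BIK} W. Burstein, A. Iosevich, and B. Krause, ``Fourier ratio and restricted isometry via entropic descent,'' arXiv:2609.22568, 2026.
\bibitem{HIKP} H. Hassanieh, P. Indyk, D. Katabi, and E. Price, ``Nearly optimal sparse Fourier transform,'' in \emph{Proc. STOC}, 2012.
\bibitem{Erd} T. Erd\'elyi, ``Inequalities for exponential sums,'' \emph{Sb. Math.}, vol. 208, 2017.
\bibitem{FR} S. Foucart and H. Rauhut, \emph{A Mathematical Introduction to Compressive Sensing}. Birkh\"auser, 2013.
\end{thebibliography}

\end{document}
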